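\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bfC}{{\mathbf C}}
\newcommand{\bfP}{{\mathbf P}}
\newcommand{\bfR}{{\mathbf R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\eps}{\varepsilon}

\title{Conformally Einstein-Maxwell K\"ahler metrics exist on all compact toric K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth projective toric variety, of any dimension, admits a conformally K\"ahler, Einstein-Maxwell metric. More precisely, such a metric exists in the K\"ahler classes obtained by slightly perturbing the class of any Mori extremal contraction. No hypothesis on the automorphism group, the Futaki invariant or stability is needed. For a birational contraction the Killing potential is found as a mountain pass point of the volume functional. The proof uses an explicit scalar-flat structure on the contracted cone and a positive mass inequality for lattice polytopes.
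\end{abstract}

\maketitle

\section{Introduction.}

Let $M$ be a compact complex manifold of dimension $m\ge2$, $g$ a K\"ahler metric on $M$, and $f$ a positive function such that $K=J\mathrm{grad}_gf$ is a Killing vector field. If $\tilde g=f^{-2}g$ has constant scalar curvature, then $\tilde g$ is called a conformally K\"ahler, Einstein-Maxwell (cKEM) metric, and $g$ a conformally Einstein-Maxwell K\"ahler metric \cite{AM}, \cite{FO}. The case of constant $f$ is that of constant scalar curvature K\"ahler (cscK) metrics.

Most known examples with non-constant $f$ come from separation of variables. LeBrun \cite{L1}, \cite{L2} constructed them on the Hirzebruch surfaces, and Viza de Souza \cite{V} found more on the first of these. Koca and T{\o}nnesen-Friedman \cite{KT} treated ruled surfaces of higher genus. In higher dimensions there are examples on products with $\bfC\bfP^1$, due to Futaki and Ono \cite{FO17}, and on admissible projective bundles over cscK manifolds, due to Apostolov, Maschler and T{\o}nnesen-Friedman \cite{AMT}.

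The general theory has two parts. First, $f$ has to be a critical point of a volume functional \cite{FO17}, which is neither convex nor proper. Secondly, for a critical $f$ there are further obstructions. Futaki and Ono \cite{FO} and Lahdili \cite{La} showed that the centralizer of $K$ in the reduced automorphism group must be reductive, and a weighted K-stability is also necessary \cite{AM}. Jubert and Pan \cite{JP} recently proved that a uniform version of this stability is sufficient. These results do not tell us whether a given manifold has a K\"ahler class and a critical $f$ for which stability holds.

In this paper we settle this question for toric manifolds. Our main result, Theorem \ref{main}, shows that {\it every compact toric K\"ahler manifold admits a cKEM metric}, and that $f$ can be taken non-constant unless the manifold is $\bfC\bfP^m$. By contrast, a toric manifold with non-reductive automorphism group has no cscK metric in any K\"ahler class. So on toric manifolds the freedom in the choice of $K$ removes every obstruction, once the class is suitably chosen.

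The class is supplied by Mori theory. We give the curves of an extremal ray of positive anticanonical degree a small area $\eps$, and look for $f$ whose minimum is about $\rho$ times its slope. If the contraction is birational and $\eps\ll\rho\ll1$, the volume functional sees only the cone of the contracted variety at a fixed point, and to leading order it is independent of $\rho$. Two small corrections remain. The contracted curves make the functional increase with $\rho$, because their anticanonical degree is positive. The rest of the manifold makes it decrease with $\rho$, by a positive mass inequality. Between these two regimes there is a critical point, and its stability is inherited from the cone.

Several ideas are borrowed. The tensor on the cone is an operator form of the hamiltonian $2$-form ansatz of Apostolov, Calderbank and Gauduchon \cite{ACG}; compare the Sasaki joins of Boyer and T{\o}nnesen-Friedman \cite{BT}. The functional on the Reeb cone is that of \cite{BHLT}. The role of the mass is modelled on Schoen's solution of the Yamabe problem \cite{S}, and the compactness argument for convex functions follows Donaldson \cite{D}. The results used without proof are Theorem \ref{YTD}, Reid's description of toric extremal rays, and LeBrun's examples on Hirzebruch surfaces.

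In section 2 we state the main theorem and show that stability persists near certain non-compact models. In section 3 we construct the model on the cone. In section 4 we determine the signs of the two corrections. In section 5 we prove the main theorem and give examples.

\section{Toric set-up and stability.}

Let $M$ be a smooth projective toric variety. Its Mori cone is a strictly convex polyhedral cone. Since $-K_M$ is effective and non-zero, this cone has an extremal ray $\cR$ with $-K_M\cdot\cR>0$. We say that a real nef class {\it supports} $\cR$ if it vanishes on $\cR$ and is positive on the rest of the Mori cone. Such classes always exist.

\begin{thm}\label{main}
Let $M\ne\bfC\bfP^m$ be a smooth projective toric variety of dimension $m\ge2$. Let $\cR$ be an extremal ray with $-K_M\cdot\cR>0$, $\Omega_0$ a class supporting $\cR$, and $\Omega_1$ a K\"ahler class. Then for all sufficiently small $\eps>0$ the class $\Omega_0+\eps\Omega_1$ contains a toric K\"ahler metric $g$ with a non-constant positive Killing potential $f$ such that $f^{-2}g$ has positive constant scalar curvature.

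In particular, every compact toric K\"ahler manifold admits a cKEM metric.
\end{thm}

The last statement includes $\bfC\bfP^m$, by the Fubini-Study metric.

We consider polyhedra $P=\{q\in\bfR^m\ |\ L_\iota(q)\ge0\}$ with non-empty interior $P^\circ$. Here $L_\iota=\nu_\iota+d_\iota$, where the $\nu_\iota$ are finitely many distinct primitive integral linear forms. The measure $d\sigma$ on $P\cap\{L_\iota=0\}$ is defined by $d\sigma\wedge dL_\iota=\pm dq$. For an affine function $f$ with $f\ge c_0(1+|q|)$ on $P$, $c_0>0$, we put
$$
\cE_P(f)=\frac{\int_{\partial P}f^{2-2m}d\sigma}{\left(\int_Pf^{-2m}dq\right)^{(m-1)/m}},\qquad
c(P,f)=\frac{\int_{\partial P}f^{2-2m}d\sigma}{\int_Pf^{-2m}dq},
$$
$$
\cF_{P,f}(\varphi)=\int_{\partial P}\varphi f^{1-2m}d\sigma-c(P,f)\int_P\varphi f^{-2m-1}dq.
$$
For a moment polytope, $\cE_P^m$ is the volume functional of \cite{FO17} up to a constant. Differentiating, we see that $f$ is a critical point of $\cE_P$ if and only if $\cF_{P,f}$ vanishes on affine functions. Multiplying $f$ by a positive constant, or dilating $P$ and $f$ together, leaves $\cE_P(f)$ unchanged and multiplies $\cF_{P,f}$ by a positive constant.

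Fix $q_0\in P^\circ$. A continuous convex function $\varphi$ on $P$ is {\it normalized} if $\varphi\ge\varphi(q_0)=0$.

\begin{thm}[\cite{J}, \cite{JP}]\label{YTD}
Let $P$ be the moment polytope of a K\"ahler class $\Omega$ on $M$, and $f$ a critical point of $\cE_P$. Suppose that there is $\delta>0$ such that
\begin{equation}\label{stable}
\cF_{P,f}(\varphi)\ge\delta\int_{\partial P}\varphi f^{1-2m}d\sigma\quad\text{for all normalized }\varphi.
\end{equation}
Then $\Omega$ contains a toric K\"ahler metric $g$ such that $f^{-2}g$ has constant scalar curvature $2c(P,f)$.
\end{thm}

Indeed, (\ref{stable}) is uniform K-stability for the weights $f^{1-2m}$ and $2c(P,f)f^{-2m-1}$. It implies that the weighted Mabuchi energy is coercive modulo the complex torus, by \cite[section 7]{J}; see also \cite{Liu}. Coercivity implies existence by \cite{JP}, which extends the work of Chen and Cheng \cite{CC} to weights that need not be log-concave.

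We say that $(P_j,f_j)$ {\it converges} to $(P,f)$ if the following hold:
\begin{itemize}
\item[(i)] the $P_j$ are defined by the same forms $\nu_\iota$, and $d_{\iota,j}\to d_\iota\in\bfR\cup\{+\infty\}$;
\item[(ii)] $P$ is defined by the inequalities with $d_\iota$ finite, and $P^\circ\ne\emptyset$;
\item[(iii)] $f_j\to f$, and $f_j\ge c_0(1+|q|)$ on $P_j$ with $c_0>0$ independent of $j$.
\end{itemize}
The function $(1+|q|)^{2-2m}$ is integrable on hyperplanes, and its integral over a hyperplane at distance $d$ from the origin is $O(d^{1-m})$. So by dominated convergence $c(P_j,f_j)\to c(P,f)$, and $\cE_{P_j}$ and its differential at $f_j$ converge to those of $\cE_P$ at $f$.

We call $(P,f)$ a {\it model} if there is a continuous positive definite matrix function $H$ on $P^\circ$ such that $\int_P|H|f^{-2m}dq<\infty$ and
\begin{equation}\label{model}
\cF_{P,f}(\psi)=\int_Pf^{1-2m}\,H\cdot\nabla^2\psi\,dq\quad\text{for all }\psi\in C_c^\infty(\bfR^m).
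\end{equation}
Here $H\cdot\nabla^2\psi=\sum H^{il}\psi_{il}$.

\begin{prop}\label{open}
Suppose that the $P_j$ are compact and that $(P_j,f_j)$ converges to a model $(P,f)$. Then $(P_j,f_j)$ satisfies $(\ref{stable})$ for all large $j$.
\end{prop}

\begin{proof}
Fix $q_0\in P^\circ$. If the assertion fails, then along a subsequence there are normalized $\varphi_j$ with
\begin{equation}\label{contra}
\int_{\partial P_j}\varphi_jf_j^{1-2m}d\sigma=1,\qquad
\liminf\ c(P_j,f_j)\int_{P_j}\varphi_jf_j^{-2m-1}dq\ge1.
\end{equation}

We first show that no part of the second integral escapes to infinity or to the boundary. Choose a unit vector on which $df_j$ vanishes. On a chord of $P_j$ in that direction $f_j$ is constant, and the length of the chord is at most $2f_j/c_0$. On the chord, $\varphi_j$ is at most the sum of its values at the two end points. Hence for every $T>0$
\begin{equation}\label{tail}
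\int_{P_j\cap\{f_j\ge T\}}\varphi_jf_j^{-2m-1}dq\le C_1\int_{\partial P_j\cap\{f_j\ge T\}}\varphi_jf_j^{-2m}d\sigma\le\frac{C_1}T.
\end{equation}
Taking $T=c_0$, we see that the non-negative convex functions $\varphi_j$ are locally bounded in $L^1$. So a subsequence converges locally uniformly on $P^\circ$ to a convex function $\varphi\ge\varphi(q_0)=0$.

Write $q=q_0+r(q'-q_0)$ with $q'\in\partial P_j$ and $0\le r\le1$. Then $\varphi_j(q)\le\varphi_j(q')$ and $dq=L_{\iota,j}(q_0)r^{m-1}dr\,d\sigma(q')$. If $f_j(q)\le T$ and $r\ge1/2$, then $q'$ lies in a ball depending only on $T$. Thus for $\eta\le 1/2$ the region $\{f_j\le T,\ r\ge1-\eta\}$ contributes at most $C_T\eta$ to the second integral in (\ref{contra}). The region $\{f_j\le T,\ r\le1-\eta\}$ lies in a fixed compact subset of $P^\circ$ for large $j$. Together with (\ref{tail}) this gives
\begin{equation}\label{nonzero}
c(P,f)\int_P\varphi f^{-2m-1}dq\ge1.
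\end{equation}

Let $\psi$ be the maximum of $0$ and finitely many tangent functions of $\varphi$ at points of differentiability. Supporting affine functions of $\varphi_j$ at these points converge to the tangent functions. So (\ref{contra}) and Fatou's lemma give $\int_{\partial P}\psi f^{1-2m}d\sigma\le1$.

Mollify $\psi$, multiply it by a cut-off function of the ball of radius $T$, and apply (\ref{model}). The error caused by the cut-off is $O(\int_{|q|\ge T}|H|f^{-2m}dq)$, which tends to zero as $T\to\infty$. It follows that for any $\chi\in C_c(P^\circ)$ with $0\le\chi\le1$
$$
\int_P\chi f^{1-2m}H\cdot\nabla^2\psi\le\cF_{P,f}(\psi)\le1-c(P,f)\int_P\psi f^{-2m-1}dq,
$$
where $\nabla^2\psi$ is understood as a measure. Now let $\psi$ increase to $\varphi$. By (\ref{nonzero}) we obtain $\nabla^2\varphi=0$. Hence $\varphi$ is affine, and so $\varphi=0$. This contradicts (\ref{nonzero}).
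\end{proof}

We next describe the polytope near an extremal ray. By Reid's theorem \cite[section 2]{R} (see also \cite{Ba}), there are ray generators $u_0,\dots,u_k,v_1,\dots,v_n$ of the fan, with $k\ge1$ and $k+n=m$, and integers $a_i\ge0$, with the following properties. We have
$$
u_0+\dots+u_k=a_1v_1+\dots+a_nv_n,
$$
and omitting any one $u_j$ from the list leaves the generators of a maximal cone. The ray $\cR$ is spanned by a curve $Z$ whose intersection number is $1$ with the divisors of the $u_j$, $-a_i$ with that of $v_i$, and $0$ with the other invariant prime divisors. Thus
$$
\tau:=-K_M\cdot Z=k+1-\sum_ia_i\ge1.
$$
Since $M\ne\bfC\bfP^m$ we have $n\ge1$.

Normalize $\Omega_1\cdot Z=1$, and let $P_\eps$ be the polytope of $\Omega_0+\eps\Omega_1$. Let $x_j$ and $y_i$ be its defining functions corresponding to $u_j$ and $v_i$. We use $q=(x_1,\dots,x_k,y_1,\dots,y_n)$ as lattice coordinates. With $p=\sum a_iy_i$ we then have $x_0=\eps+p-x_1-\dots-x_k$. For $\eta\ge0$ put
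$$
U_\eta=\{q\ |\ x_1,\dots,x_k,y_1,\dots,y_n\ge0,\ \ x_1+\dots+x_k\le\eta+p\}.
$$

\begin{lem}\label{local}
We have $P_\eps=U_\eps\cap\{\nu_\iota+d_\iota(\eps)\ge0,\ \iota\in I\}$, where $I$ indexes the remaining facets, $d_\iota$ is affine in $\eps$, and $d_\iota(0)>0$.
\end{lem}

\begin{proof}
Only the last inequality needs proof. The face $F=\{y=0\}$ of $P_\eps$ is a simplex containing the origin. An edge leaving $F$ corresponds to a curve with positive intersection with the divisor of some $v_i$. This curve is not in $\cR$, so the lattice length of the edge is at least some $c_1>0$ independent of $\eps$.

Let $\iota\in I$, and take a vertex of $F$ at which $L_\iota|_F$ is least. There $L_\iota>0=\min_{P_\eps}L_\iota$. So $L_\iota$ decreases along some edge leaving $F$ from this vertex, and by integrality it drops by at least $c_1$. Hence $d_\iota(\eps)\ge\min_FL_\iota\ge c_1$.
\end{proof}

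We call $\cR$ {\it birational} if some $a_i$ is positive, and {\it of fibre type} otherwise.

\section{The model on the cone.}

In this section and the next, $\cR$ is birational. Then $C=U_0$ is a pointed cone with non-empty interior. We write its points as $(x_0,\dots,x_k)=p\lambda$, where $\lambda$ lies in the standard simplex $\Delta^k$ and $y\in\bfR_+^n$. Then $dq=p^kd\lambda\,dy$.

For a linear form $\ell$ that is positive on $C\setminus\{0\}$ put
$$
V(\ell)=\int_Ce^{-\ell}dq,\qquad N(\ell)=\int_{\partial C}e^{-\ell}d\sigma,\qquad G=N/V^{(m-1)/m}.
$$
Integration along rays gives, for every $\rho>0$,
\begin{equation}\label{cone}
\cE_C(\rho+\ell)=\mathrm{const}\cdot G(\ell),
\end{equation}
with a constant depending only on $m$. The function $G$ is scale invariant, and each ray of such forms meets the smooth hypersurface $\cS=\{N=mV\}$ once. For $\ell\in\cS$ we have $c(C,1+\ell)=2m(2m-1)$.

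We call $\ell$ {\it symmetric} if $\ell=\sum b_iy_i$. In this case put $\alpha_i=a_i/b_i$, $B=\sum b_i$ and
$$
\theta_i(s)=\frac1{1-\alpha_is},\qquad R(s)=\prod_i\theta_i(s)=\sum_{j\ge0}h_js^j.
$$
The $h_j$ are the complete symmetric polynomials of the $\alpha_i$. The difference $h_j^2-h_{j-1}h_{j+1}$ is a Schur polynomial. So the ratios $r_j=h_{j+1}/h_j$ are non-increasing, and they are strictly decreasing if at least two $a_i$ are positive. Also $r_j\ge\alpha_{\max}:=\max\alpha_i$.

We have $\int_{\bfR_+^n}(p^j/j!)e^{-\ell}dy=h_j/\prod b_i$. Applying this to $C$ and to each of its facets, we obtain
\begin{equation}\label{VN}
V=\frac{h_k}{\prod b_i},\qquad N=\frac{Bh_k+\tau h_{k-1}}{\prod b_i}.
\end{equation}
If $B=1$ then $h_k\ge1$ and $G\ge(\prod b_i)^{-1/m}$. Therefore $G$ attains its minimum $G_0$ over the symmetric elements of $\cS$ on a non-empty compact set $\cK$.

Fix $\ell\in\cK$. Write $[s^j]$ for the coefficient of $s^j$ in a power series, and put
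$$
A=B-m+1,\qquad \Lambda(s)=\frac{(A+\tau s)R(s)}{h_k}=\sum_jc_js^j,\qquad \beta(t)=\sum_{j=0}^kc_{k-j}t^j.
$$

\begin{lem}\label{beta}
We have $\beta(0)=1$ and $\beta(\alpha_i)=b_i$. Moreover $r_k\le1$, $1\le b_i\le k$, and $\beta\ge1$ on $[0,\alpha_{\max}]$.
\end{lem}

\begin{proof}
The condition $N=mV$ reads
\begin{equation}\label{A1}
c_k=A+\tau/r_{k-1}=1,
\end{equation}
so $\beta(0)=1$. By (\ref{VN}), $V$ and $N$ are the coefficients of $s^k$ in $\prod(b_i-a_is)^{-1}$ and in $(B+\tau s)\prod(b_i-a_is)^{-1}$. Hence the critical point equation $\partial N/\partial b_i=(m-1)\partial V/\partial b_i$ becomes
$$
b_i=[s^k]\Lambda\theta_i=\beta(\alpha_i).
$$
Multiply this by $\alpha_i$ and sum, using $\sum\alpha_i\theta_i=R'/R$. We get $\sum a_i=(k+1)Ar_k+k\tau$, that is,
\begin{equation}\label{A2}
A=(1-\tau)/r_k\le0.
\end{equation}
From (\ref{A1}), (\ref{A2}) and $r_k\le r_{k-1}$ we obtain $1\le A+\tau/r_k=1/r_k$. So $\alpha_i\le r_k\le1$.

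If $a_i>0$ then $b_i=a_i/\alpha_i\ge1$, and if $a_i=0$ then $b_i=\beta(0)=1$. Since $B\le m-1$ by (\ref{A2}), it follows that $b_i\le m-1-(n-1)=k$.

Finally, $c_j$ has the sign of $A+\tau h_{j-1}/h_j$, where $h_{-1}=0$, and this expression is non-decreasing in $j$. So there is $j_0\ge0$ such that the coefficients of $\beta(t)-1$ are non-negative up to degree $j_0$ and non-positive after it. Then $(\beta(t)-1)/t^{j_0}$ is non-increasing for $t>0$. It is non-negative at $\alpha_{\max}$, and hence on $(0,\alpha_{\max}]$.
\end{proof}

Put $z_i=b_iy_i$, so that $\ell=\sum z_i$ and $p=\sum\alpha_iz_i$. On $\bfR^n$ with the inner product $\langle\xi,\xi\rangle_z=\sum z_i\xi_i^2$ consider the self-adjoint operator
$$
(W\xi)_i=\alpha_i\Big(\xi_i-\frac1p\sum_l\alpha_lz_l\xi_l\Big).
$$
It annihilates $(1,\dots,1)$, and $0\le W\le\alpha_{\max}$ by the Cauchy-Schwarz inequality. Define
$$
Q(\xi,\xi)=\sum_{i,l} Q^{il}\xi_i\xi_l=\langle\beta(W)\xi,\xi\rangle_z.
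$$
By Lemma \ref{beta} we have $Q(\xi,\xi)\ge\sum z_i\xi_i^2$.

\begin{lem}\label{Q}
On $\{z_i=0\}$ we have $Q^{il}=0$ for all $l$, and $\sum_l\partial_l(p^kQ^{il})=b_ip^k$, where $\partial_l=\partial/\partial z_l$. Moreover
$$
\sum_{i,l}\partial_i\partial_l(p^kQ^{il})=k(k+1)p^{k-1}.
$$
\end{lem}

\begin{proof}
Put $\gamma_i=\alpha_i\theta_i$, $p_s=\sum\gamma_iz_i$ and $Y_i=\gamma_iz_i/p_s$, all regarded as power series in $s$. We denote $d/ds$ by a prime. Then $\gamma_i'=\gamma_i^2$, $\sum\gamma_i=R'/R$ and $s\sum\alpha_i\gamma_iz_i=p_s-p$. Using the last identity, one checks that the matrix of the quadratic form $\langle(1-sW)^{-1}\xi,\xi\rangle_z$ is
$$
E^{il}=z_i\theta_i\delta_{il}-s\,\frac{\gamma_iz_i\gamma_lz_l}{p_s}.
$$
Thus $Q^{il}=[s^k]\Lambda E^{il}$, which vanishes when $z_i=0$. Next,
$$
\sum_lE^{il}\alpha_l=pY_i,\qquad \sum_l\partial_lE^{il}=\theta_i-s\frac{R'}RY_i-sY_i'.
$$
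Hence
$$
R\,p^{-k}\sum_l\partial_l(p^kE^{il})=R\theta_i+\Big(k-s\frac d{ds}\Big)(RY_i).
$$
The coefficient $[s^k]$ vanishes on the image of $k-s\,d/ds$. Multiplying by $(A+\tau s)/h_k$ and taking this coefficient, we therefore get
\begin{equation}\label{div}
\sum_l\partial_l(p^kQ^{il})=p^k\Big(b_i+\frac\tau{h_k}[s^{k-1}]RY_i\Big).
\end{equation}
Since $Y_i=0$ on $\{z_i=0\}$, this proves the first assertion. Furthermore
$$
\sum_i\partial_i(p^kRY_i)=p^k\Big(\frac R{p_s}\Big)'+\frac ks\Big(p^{k-1}R-p^k\frac R{p_s}\Big).
$$
In the coefficient of $s^{k-1}$ the two terms containing $p_s$ cancel, leaving $kh_kp^{k-1}$. So the divergence of (\ref{div}) is $k(\sum a_i+\tau)p^{k-1}=k(k+1)p^{k-1}$.
\end{proof}

For a linear form $\nu=\sum_{j=0}^k\nu_jx_j+\sum\mu_iy_i$ and a point $(\lambda,y)$ of $C^\circ$, put
$$
\bar\nu=\sum\lambda_j\nu_j,\qquad \mathrm{Var}_\lambda(\nu)=\sum\lambda_j(\nu_j-\bar\nu)^2,\qquad \xi_i=\frac{\mu_i+a_i\bar\nu}{b_i},
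$$
and define
\begin{equation}\label{H}
H(\nu,\nu)=Q(\xi,\xi)+p\,\mathrm{Var}_\lambda(\nu).
\end{equation}
This is unchanged if a multiple of $\sum x_j-p$ is added to $\nu$, so $H$ is well defined. It is positive definite, it is homogeneous of degree one in $q$, and $|H|=O(|q|)$. Since $\beta(W)$ fixes $(1,\dots,1)$, we have
\begin{equation}\label{Euler}
H(\ell,\nu)=\sum z_i\xi_i=\nu(q).
\end{equation}

We shall use the following identity on the simplex, which is obtained by integrating by parts twice. Here $\mathrm{Var}_\lambda$ is regarded as a matrix function on $\Delta^k$.
\begin{equation}\label{FS}
\int_{\Delta^k}\mathrm{Var}_\lambda\cdot\nabla^2\psi\,d\lambda=\int_{\partial\Delta^k}\psi\,d\sigma-k(k+1)\int_{\Delta^k}\psi\,d\lambda.
\end{equation}

\begin{prop}\label{conemodel}
Let $\ell\in\cK$. For all $\psi\in C_c^\infty(\bfR^m)$ we have
\begin{equation}\label{flat}
\int_{\partial C}\psi\,d\sigma=\int_CH\cdot\nabla^2\psi\,dq,
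\end{equation}
and $(C,1+\ell)$ is a model.
\end{prop}

\begin{proof}
The map $(\lambda,y)\mapsto q$ is affine in each of $\lambda$ and $y$ separately. Hence
$$
H\cdot\nabla^2\psi=Q\cdot\nabla_z^2\psi+p^{-1}\mathrm{Var}_\lambda\cdot\nabla_\lambda^2\psi.
$$
By (\ref{FS}), the integral of the second term is the integral of $\psi$ over the facets $x_j=0$, minus $k(k+1)\int_C\psi p^{-1}dq$. By Lemma \ref{Q}, the integral of the first term is the integral of $\psi$ over the facets $y_i=0$, plus $k(k+1)\int_C\psi p^{-1}dq$. There is no contribution from $p=0$, since the boundary terms there are $O(p^k)$. This proves (\ref{flat}).

Now apply (\ref{flat}) to $\psi\,v(\ell)$ with $v(\ell)=(1+\ell)^{1-2m}$. By (\ref{Euler}),
$$
H\cdot\nabla^2(\psi v)=vH\cdot\nabla^2\psi+2v'\,q\cdot\nabla\psi+\ell v''\psi.
$$
The vector field $q$ is tangent to $\partial C$. So the last two terms integrate to
$$
-\int_C(2mv'+\ell v'')\psi\,dq=2m(2m-1)\int_C\psi(1+\ell)^{-2m-1}dq.
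$$
This is (\ref{model}). The integrability condition holds because $|H|=O(|q|)$ and $m\ge2$.
\end{proof}

Let $\psi$ be smooth on $C\setminus\{0\}$ and homogeneous of degree $e\ge1$. Applying (\ref{flat}) to cut-offs of $\psi e^{-\ell}$, and using (\ref{Euler}), we obtain
\begin{equation}\label{homog}
\int_{\partial C}\psi e^{-\ell}d\sigma=\int_C\big(H\cdot\nabla^2\psi+(m-e)\psi\big)e^{-\ell}dq.
\end{equation}

\begin{lem}\label{isolated}
There is a neighbourhood of $\cK$ in $\cS$ on which $G>G_0$ outside $\cK$.
\end{lem}

\begin{proof}
Every linear form is uniquely the sum of a symmetric one and a form $u=\sum\nu_jx_j$ with $\sum\nu_j=0$. By permutation symmetry, the derivative of $G$ in the direction $u$ vanishes at every symmetric form, and so do those of $N$ and $V$. It therefore suffices to show that the second derivative of $\log G$ in the direction $u\ne0$ is positive at each $\ell\in\cK$.

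By (\ref{homog}) with $\psi=u^2$, this second derivative is
$$
\frac1{mV}\int_C\big(2H(u,u)-u^2\big)e^{-\ell}dq.
$$
We have $u=p\bar\nu$ and $H(u,u)\ge p\,\mathrm{Var}_\lambda(u)$. The average of $\mathrm{Var}_\lambda(u)$ over $\Delta^k$ is $k+1$ times that of $\bar\nu^2$. So the integral is at least a positive multiple of $2(k+1)h_{k+1}-(k+2)h_{k+2}$. This is positive because $r_{k+1}\le r_k\le1$.
\end{proof}

\section{Variation of the volume functional with the scale.}

By (\ref{cone}) the functional of the cone does not depend on $\rho$. We now show that resolving the vertex and truncating the cone have opposite effects.

\begin{prop}\label{inner}
There are a neighbourhood $\cU$ of $\cK$ in $\cS$ and $\eta_0>0$ such that $\partial_\rho\cE_{U_1}(\rho+\ell)>0$ for all $\ell\in\cU$ and $\rho\ge1/\eta_0$.
\end{prop}

\begin{proof}
By dilation, $\cE_{U_1}(\rho+\ell)=\cE_{U_\eta}(1+\ell)$ with $\eta=1/\rho$. Parametrizing $U_\eta$ by $(x_0,\dots,x_k)=(\eta+p)\lambda$, we see that the right hand side is smooth in $(\eta,\ell)$ up to $\eta=0$. We have to show that its $\eta$-derivative is negative for small $\eta>0$, uniformly near $\cK$.

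Suppose first that at least two $a_i$ are positive, so that $k\ge2$. For symmetric $\ell$ we expand $(\eta+p)^k$ and use
$$
\int_{\bfR_+^n}\frac{p^j}{j!}(1+\ell)^{-e}dy=\frac{\Gamma(e-j-n)}{\Gamma(e)}\frac{h_j}{\prod b_i}.
$$
Up to factors independent of $\eta$, the interior and the boundary integral in $\cE_{U_\eta}(1+\ell)$ are respectively
$$
h_k+mh_{k-1}\eta+O(\eta^2),\qquad (Bh_k+\tau h_{k-1})+(m-1)(Bh_{k-1}+\tau h_{k-2})\eta+O(\eta^2).
$$
Hence
$$
\partial_\eta\big|_{\eta=0}\log\cE_{U_\eta}(1+\ell)=\frac{(m-1)\tau\,(h_kh_{k-2}-h_{k-1}^2)}{h_k(Bh_k+\tau h_{k-1})}<0,
$$
and the assertion follows by continuity.

Suppose next that only $a_1$ is positive, and let $\ell\in\cS$ be arbitrary. A translation in $y_1$ takes $U_\eta$ onto $C_\eta=C\cap\{p\ge\eta\}$. After a dilation we get
$$
\cE_{U_\eta}(1+\ell)=\cE_{C_{\eta'}}(1+\ell),\qquad \eta'=\frac{\eta}{1-\eta\,a_1^{-1}\partial\ell/\partial y_1}.
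$$
So it suffices to treat $C_\eta$. In passing from $C$ to $C_\eta$, the interior integral changes by $O(\eta^{k+1})$. The boundary gains the facet $p=\eta$ and loses a part of each of the $k+1$ facets $x_j=0$. The boundary integral therefore changes by
$$
\Big(1-\frac{k+1}{a_1}\Big)\frac{\eta^k}{k!}\int_{C\cap\{p=0\}}(1+\ell)^{2-2m}dy_2\cdots dy_n+O(\eta^{k+1}).
$$
The leading coefficient is negative since $\tau>0$. Both integrals are smooth in $(\eta,\ell)$, so these expansions can be differentiated, and the assertion follows.
\end{proof}

By Lemma \ref{local}, the limit polytope $P_0=C\cap\{\nu_\iota+d_\iota\ge0,\ \iota\in I\}$, where $d_\iota=d_\iota(0)>0$, coincides with $C$ near the origin. Let $\partial'P_0$ be the union of its facets with $\iota\in I$. We define the {\it mass} by
$$
\mathfrak m(\ell)=\int_{\partial C\setminus P_0}\ell^{2-2m}d\sigma-\int_{\partial'P_0}\ell^{2-2m}d\sigma.
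$$
Its positivity will come from the integrality of the $\nu_\iota$, through the following lemma.

\begin{lem}\label{systole}
Let $m\ge3$, $\ell\in\cK$, and let $\nu$ be an integral linear form. At any point $q\in C^\circ$ with $\ell(q)=1$ and $u:=|\nu(q)|>0$ we have
$$
2u^2+(m-2)H(\nu,\nu)>u.
$$
\end{lem}

\begin{proof}
Let $\omega(t)$ be the least variance of an integer-valued random variable with mean $t$. The function $\omega$ has period $1$. Taking sums of independent copies, we see that $\omega(at)\le a\omega(t)$ for integers $a\ge0$. Since $X^2\ge|X|$ for integers $X$, we also have $t^2+\omega(t)\ge|t|$.

Write $\nu$ with integer coefficients $\nu_j,\mu_i$, and put $t_i=\mu_i+a_i\bar\nu$. Then $u=|\sum y_it_i|$, $\mathrm{Var}_\lambda(\nu)\ge\omega(\bar\nu)$, and
$$
t_i^2+a_i\omega(\bar\nu)\ge t_i^2+\omega(t_i)\ge|t_i|.
$$
By (\ref{H}) and the lower bound for $Q$,
$$
H(\nu,\nu)\ge\sum_iy_i\Big(\frac{t_i^2}{b_i}+a_i\omega(\bar\nu)\Big).
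$$

If $n\ge2$, then $b_i\le k\le m-2$ by Lemma \ref{beta}. So $(m-2)H(\nu,\nu)\ge\sum y_i|t_i|\ge u$.

If $n=1$, then $N=mV$ gives $b_1=a_1<m$. Hence $y_1=1/a_1$ and $u=|t_1|/a_1$, and
$$
2u^2+(m-2)H(\nu,\nu)\ge mu^2+\omega(\bar\nu)>\frac{t_1^2+a_1\omega(\bar\nu)}{a_1}\ge u.
$$
\end{proof}

\begin{prop}\label{mass}
We have $\mathfrak m(\ell)>0$ for every $\ell\in\cK$.
\end{prop}

\begin{proof}
Suppose first that $m\ge3$. The function $\varphi=\max_{\iota\in I}(-\nu_\iota/d_\iota)$ is convex and positive on $C\setminus\{0\}$, and $P_0=C\cap\{\varphi\le1\}$. Let $S=C\cap\{\ell=1\}$, and let $S_\iota\subset S$ be the part where the maximum is attained by $\iota$. We give $S$ and $\partial S$ the measures whose products with $\ell^{m-1}d\ell$ and $\ell^{m-2}d\ell$ are $dq$ and $d\sigma$. Radial projection onto $S$ gives
\begin{equation}\label{massS}
\mathfrak m(\ell)=\frac1{m-1}\int_{\partial S}\varphi^{m-1}-\sum_\iota\int_{S_\iota}\frac{\varphi^{m-2}}{d_\iota}.
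\end{equation}
For $e=1$, formula (\ref{homog}) reads
$$
\int_{\partial S}\psi=\int_S\big(H\cdot\nabla^2\psi+m(m-1)\psi\big).
$$
We apply this to smooth convex approximations of the convex function $\psi=\varphi^{m-1}/\ell^{m-2}$, obtained by mollifying on $\{\ell=1\}$. In the interior of $S_\iota$ we have, by (\ref{Euler}),
$$
H\cdot\nabla^2\psi=(m-1)(m-2)\varphi^{m-3}\big(H(d\varphi,d\varphi)-\varphi^2\big).
$$
Put $u=-\nu_\iota=d_\iota\varphi$ on $S_\iota$. By Fatou's lemma and Lemma \ref{systole},
$$
\frac1{m-1}\int_{\partial S}\varphi^{m-1}\ge\sum_\iota\int_{S_\iota}\frac{\varphi^{m-3}}{d_\iota^2}\big(2u^2+(m-2)H(\nu_\iota,\nu_\iota)\big)>\sum_\iota\int_{S_\iota}\frac{\varphi^{m-2}}{d_\iota}.
$$
By (\ref{massS}) this proves the proposition for $m\ge3$.

If $m=2$, then $C$ is the quadrant in the lattice coordinates $(x_0,x_1)$, and $\ell=x_0+x_1$. The chain of edges $\partial'P_0$ joins a point $(X,0)$ to a point $(0,Y)$, and the first integral in $\mathfrak m(\ell)$ equals $1/X+1/Y$. Along the chain $\ell$ rises to its maximum $T$ and then falls. On an edge where $\ell$ is not constant we have $d\sigma\le|d\ell|$, by integrality. An edge on which $\ell=T$ has lattice length at most $T$. So the second integral is at most
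$$
\Big(\frac1X-\frac1T\Big)+\Big(\frac1Y-\frac1T\Big)+\frac1T,
$$
and $\mathfrak m(\ell)\ge1/T$.
\end{proof}

\begin{prop}\label{outer}
There are a neighbourhood $\cU$ of $\cK$ in $\cS$ and $\rho_0>0$ such that $\partial_\rho\cE_{P_0}(\rho+\ell)<0$ for all $\ell\in\cU$ and $0<\rho\le\rho_0$.
\end{prop}

\begin{proof}
The boundary and interior integrals in $\cE_C(\rho+\ell)$ are $N_0\rho^{1-m}$ and $D_0\rho^{-m}$, where $N_0$ and $D_0$ are positive functions of $\ell$. The corresponding integrals for $P_0$ differ from these by functions that are smooth in $(\rho,\ell)$ up to $\rho=0$. For the boundary integral the difference at $\rho=0$ is $-\mathfrak m(\ell)$. Hence
$$
\partial_\rho\log\cE_{P_0}(\rho+\ell)=-(m-1)\rho^{m-2}\big(\mathfrak m(\ell)/N_0+O(\rho)\big),
$$
locally uniformly in $\ell$. The assertion follows from Proposition \ref{mass}.
\end{proof}

\section{Construction of the metrics.}

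\begin{lem}\label{saddle}
Let $\cR$ be birational. Given a neighbourhood $\cU$ of $\cK$ in $\cS$ and $\delta_0>0$, the functional $\cE_{P_\eps}$ has, for all small $\eps$, a critical point $\rho+\ell$ with $\ell\in\cU$, $0<\rho\le\delta_0$ and $\eps/\rho\le\delta_0$.
\end{lem}

\begin{proof}
We may assume that $\cU$ is compact and so small that Lemma \ref{isolated} and Propositions \ref{inner} and \ref{outer} hold on it. By Sard's theorem we can choose a regular value $G_1>G_0$ of $G|_\cS$ smaller than the infimum of $G$ on $\partial\cU$. Then $\cN=\cU\cap\{G\le G_1\}$ is a compact manifold with boundary. Fix a Riemannian metric on $\cS$. The gradient of $G$ points strictly outward along $\partial\cN$. Put
$$
\Phi_\eps(\ell,\rho)=\cE_{P_\eps}(\rho+\ell)=\cE_{P_\eps/\rho}(1+\ell).
$$

By Lemma \ref{local}, $(P_\eps/\rho,1+\ell)$ converges to $(C,1+\ell)$ as $\rho\to0$ and $\eps/\rho\to0$. In view of (\ref{cone}), there is a positive $\delta\le\min(\delta_0,\eta_0,\rho_0)$ such that the $\ell$-gradient of $\Phi_\eps$ points strictly outward along $\partial\cN$ whenever $\eps/\delta\le\rho\le\delta$. We fix this $\delta$.

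As $\eps\to0$, the pair $(P_\eps/\eps,\delta^{-1}+\ell)$ converges to $(U_1,\delta^{-1}+\ell)$, and $(P_\eps,\delta+\ell)$ converges to $(P_0,\delta+\ell)$. So for small $\eps$ Propositions \ref{inner} and \ref{outer} give
$$
\partial_\rho\Phi_\eps>0\ \text{ on }\cN\times\{\eps/\delta\},\qquad \partial_\rho\Phi_\eps<0\ \text{ on }\cN\times\{\delta\}.
$$

Consider the downward gradient flow of $\Phi_\eps$ on $\cN\times[\eps/\delta,\delta]$, with the product metric. It cannot leave through the side $\partial\cN\times[\eps/\delta,\delta]$, and it leaves transversally through the two ends. Suppose that there is no critical point. Then every trajectory leaves in finite time. The sets of points leaving through the two ends are disjoint and open, and both meet the connected set $\{\ell\}\times[\eps/\delta,\delta]$ for any $\ell\in\cN$. This is impossible.

Hence $\Phi_\eps$ has a critical point. Since $\cE_{P_\eps}$ is invariant under scaling of $f$, this is a critical point of $\cE_{P_\eps}$ among all affine functions.
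\end{proof}

For a ray of fibre type we have $U_1=\Delta^k\times\bfR_+^n$, and a local minimum is available.

\begin{lem}\label{fibre}
Let $\cR$ be of fibre type and $m\ge3$. There is $b>0$ such that $f_0=1+b\sum y_i$ is a strict local minimum of $\cE_{U_1}$ modulo scaling, and $(U_1,f_0)$ is a model.
\end{lem}

\begin{proof}
Modulo scaling we write $f=1+\gamma+\sum b_iy_i$, where $\gamma$ is an affine function of mean zero on $\Delta^k$. Put $e=m+k\ge4$ and
$$
I_1=\int_{\partial\Delta^k}(1+\gamma)^{2-e}d\sigma,\qquad I_2=\int_{\Delta^k}(1+\gamma)^{1-e}d\lambda,\qquad I_3=\int_{\Delta^k}(1+\gamma)^{-e}d\lambda.
$$
Integration in $y$ gives
$$
\cE_{U_1}(f)=\mathrm{const}\cdot\frac{I_1+(e-2)I_2\sum b_i}{(\prod b_i)^{1/m}I_3^{(m-1)/m}}.
$$
By the inequality of arithmetic and geometric means, for fixed $\gamma$ this has a unique minimum, at $b_i=I_1/(k(e-2)I_2)$. The $m$-th power of the minimum is a constant times $I_1^kI_2^nI_3^{1-m}$.

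Let $v$ be the mean of $\gamma^2$ on $\Delta^k$. On $\partial\Delta^k$ the means of $\gamma$ and $\gamma^2$ are $0$ and $(k+2)v/k$. So the Taylor expansion of $\log(I_1^kI_2^nI_3^{1-m})$ at $\gamma=0$ has no linear term, and its quadratic term is $v/2$ times
$$
(k+2)(e-1)(e-2)+ne(e-1)-(m-1)e(e+1)=(e-2)(e-3)+2(k-1).
$$
This is positive, which proves the first assertion.

For the second, write $y=r\lambda'$ with $\lambda'\in\Delta^{n-1}$, so that $f_0=1+br$. Put
$$
w(r)=k(k+1)f_0^2+\frac{n(n-1)f_0^2}r-c(U_1,f_0),\qquad F(r)=\int_r^\infty(s-r)s^{n-1}f_0(s)^{-2m-1}w(s)\,ds.
$$
Since $f_0$ is critical, $\cF_{U_1,f_0}$ vanishes on the functions $r$ and $1$. This means that $F(0)=0$, and that $F'(0)=1$ if $n=1$ and $F'(0)=0$ if $n\ge2$.

The function $w$ is strictly convex and positive for large $r$. So $F$ is first convex, then concave, and then convex again, the first interval being possibly empty. As $F$ and $F'$ vanish at infinity, it follows that $F>0$ on $(0,\infty)$.

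Put $\Theta=r^{1-n}f_0^{2m-1}F$. Then $\Theta=O(r+r^2)$. For $\nu=\sum\nu_jx_j+\sum\mu_iy_i$ define
$$
H(\nu,\nu)=\mathrm{Var}_\lambda(\nu)+r\,\mathrm{Var}_{\lambda'}(\mu)+\Theta(r)\Big(\sum\lambda_i'\mu_i\Big)^2.
$$
This is positive definite, and $\int|H|f_0^{-2m}dq<\infty$ because $n+2<2m$. We apply (\ref{FS}) on $\Delta^k$ and on $\Delta^{n-1}$, and integrate by parts twice in $r$, using $F''=r^{n-1}f_0^{-2m-1}w$. The result is (\ref{model}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $m=2$ and $\cR$ is of fibre type, then $M$ is a Hirzebruch surface and the classes in question have small fibres. The assertion then follows from LeBrun's constructions \cite{L1}, \cite{L2}. In the other cases, suppose that the assertion fails for a sequence $\eps_j\to0$.

If $\cR$ is birational, then by Lemma \ref{saddle}, after passing to a subsequence, there are critical points $\rho_j+\ell_j$ of $\cE_{P_{\eps_j}}$ with
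$$
\rho_j\to0,\qquad \eps_j/\rho_j\to0,\qquad \ell_j\to\ell\in\cK.
$$
The dilated pairs $(P_{\eps_j}/\rho_j,1+\ell_j)$ converge to $(C,1+\ell)$, which is a model by Proposition \ref{conemodel}.

If $\cR$ is of fibre type, then $\cE_{P_{\eps_j}/\eps_j}$ converges to $\cE_{U_1}$ uniformly near $f_0$. By Lemma \ref{fibre} it has, for large $j$, a local minimum $f_j$ with $f_j\to f_0$. The pairs $(P_{\eps_j}/\eps_j,f_j)$ converge to the model $(U_1,f_0)$.

In both cases Proposition \ref{open} shows that, for large $j$, the polytope $P_{\eps_j}$ has a non-constant critical point satisfying (\ref{stable}). Theorem \ref{YTD} then produces the required metric, which is a contradiction. This completes the proof of Theorem \ref{main}.
\end{proof}

\begin{ex}
Let $Y$ be any compact toric K\"ahler manifold and $\Omega$ any K\"ahler class on $Y$. Let $\pi:M\to Y$ be the blow-up along an irreducible invariant submanifold of codimension at least two, with exceptional divisor $E$. Then $\pi^*\Omega$ supports an extremal ray of positive anticanonical degree. By Theorem \ref{main}, the class $\pi^*\Omega-\eps[E]$ contains a conformally Einstein-Maxwell K\"ahler metric for all small $\eps>0$. Gluing theorems such as \cite{APS} start from a canonical metric on $Y$. Here none is needed, and $(Y,\Omega)$ may be K-unstable.
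\end{ex}

\begin{rem}
Theorem \ref{main} applies to toric manifolds with non-reductive automorphism group. By \cite{FO} and \cite{La}, the Killing vector field we construct must then have reductive centralizer. So the reductiveness theorem restricts $K$, but it excludes no toric manifold. Our K\"ahler classes lie close to the boundary of the K\"ahler cone, and we make no claim about other classes, such as the anticanonical class of a toric Fano manifold.
\end{rem}

\end{document}
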